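\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textbf{#1}}

\title{Ghost effect of a trace of noncondensable gas\\ in strong evaporation and condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a vapor flowing between two plane condensed phases, together with a noncondensable gas whose average concentration is of the order of the Knudsen number. Aoki, Takata and Kosuge found, by numerical and formal arguments, that such a gas disappears from the bulk in the continuum limit and yet changes the limiting flow by a finite amount. We prove this for the stationary Boltzmann equation with mechanically identical hard spheres, for arbitrary wall temperatures and arbitrary unequal saturation pressures. If $\Gamma$ is the amount of noncondensable gas in mean free path units, we construct solutions whose vapor flux is of exact order $1/(1+\Gamma)$, and in which this gas is exponentially confined to the condensing wall. The proof combines bounds independent of the Knudsen number, derived from the entropy production, with a monotone flux for the concentration.
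\end{abstract}

\section{Introduction}

A vapor enclosed between two plane surfaces of its condensed phase evaporates from one of them and condenses on the other. For small Knudsen numbers the flow is expected to be uniform outside two Knudsen layers, which fix its Mach number. We refer to \cite{So} for this theory.

The picture changes if a noncondensable gas is present. Aoki, Takata and Kosuge \cite{ATK} found two different continuum limits. If the average concentration of the noncondensable gas stays positive, the flow stops, although it still affects the temperature and density fields; see also \cite{TA}. If the average concentration is of the order of the Knudsen number, the vapor keeps a finite speed and blows the other gas into the Knudsen layer of the condensing wall. There the gas reaches a finite concentration and obstructs the condensation. Thus a component which is absent from the limiting state has a finite influence on it, which is a \emph{ghost effect} in the sense of \cite{So}. This second limit was extended to general geometries in \cite{ATT}, and the associated half-space problem was computed in \cite{SAD,TAT}. These works are numerical or formal.

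The rigorous results closest to this problem are due to Brull. Following Arkeryd and Nouri \cite{AN}, he constructed $L^1$ solutions at fixed Knudsen number, with the amplitude of the vapor inflow adjusted to a prescribed weighted mass \cite{Br1,Br2}. In \cite{Br3} he justified a Hilbert expansion for the first of the two limits, close to equilibrium. Weak evaporation and condensation of a pure vapor in a half-space are treated in \cite{LY,BG}. Layers of noncondensable gas have been studied for discrete velocity models in \cite{Be,Ba}. To our knowledge the second limit has not been established for the Boltzmann equation, even for weak flows. We do so here without any smallness assumption on the wall data.

\medskip
We take the mean free path as unit of length, so that the gas occupies $0\le x\le L$ and the Knudsen number is $1/L$. The velocity is $v=(\xi,\eta)\in\R\times\R^2$, and $\jv=(1+|v|^2)^{1/2}$. As in \cite{SAD,TAT,Br1}, the vapor $A$ and the noncondensable gas $B$ have mechanically identical molecules. Their distributions satisfy
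\begin{equation}\label{eq}
\xi\,\partial_xF^A=Q(F^A,F),\qquad \xi\,\partial_xF^B=Q(F^B,F),\qquad F=F^A+F^B .
\end{equation}
Here $Q(f,g)=Q^+(f,g)-\nu[g]f$ is the hard sphere operator,
\[
Q^+(f,g)(v)=\iint|V|f(v')g(v_*')\,d\omega\,dv_*,\qquad \nu[g](v)=\int|V|g(v_*)\,dv_* ,
\]
where $V=v-v_*$, $d\omega$ is the uniform probability on $S^2$, and $v',v'_*=\frac12(v+v_*\pm|V|\omega)$.

The wall $i=0$ is at $x=0$ and the wall $i=1$ is at $x=L$. They have temperatures $T_i$ and saturation pressures $p_i$. Let
\[
M_i(v)=T_i^{-1}(2\pi T_i)^{-3/2}e^{-|v|^2/2T_i}
\]
be the wall Maxwellian with unit pressure. The vapor is emitted at saturation and the other gas is diffusely reflected. This means that at wall $i$
\begin{equation}\label{bc}
F^A=p_iM_i,\quad F^B=\sigma_iM_i\quad\text{for incoming }v,\qquad \int\xi F^B\,dv=0,
\end{equation}
with unknown constants $\sigma_i\ge0$. Finally we prescribe the amount of noncondensable gas,
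\begin{equation}\label{mass}
\int_0^L\!\!\int F^B\,dv\,dx=\Gamma .
\end{equation}
For fixed $\Gamma$, its average density $\Gamma/L$ is of the order of the Knudsen number.

By a \emph{solution} we mean a pair $F^A,F^B\ge0$, invariant under rotations about the $\xi$-axis and absolutely continuous in $x$ for almost every $v$, which satisfies (\ref{eq})--(\ref{mass}) almost everywhere. We also require that $F\in L^2([0,L]\times\R^3)$, that $\iint|v|^kF\,dv\,dx<\infty$ for all $k$, and that the density $n(x)=\int F\,dv$ is bounded. The vapor flux
\[
J=\int\xi F^A\,dv=\int\xi F\,dv
\]
does not depend on $x$.

The size of the effect can be guessed as follows. Drift and diffusion balance in a layer of thickness $1/|J|$. The gas $B$ therefore exerts a partial pressure of order $\Gamma|J|$ at the condensing wall, and this pressure opposes the driving difference $p_1-p_0$. One expects $|J|$ to be of order $1/(1+\Gamma)$.

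Section 2 contains the balance laws and the estimates on the collision operator. In Section 3 we bound $F$ independently of $L$, assuming that the entropy produced per transported molecule is bounded. Section 4 turns the heuristics above into two-sided estimates, under the same assumption. In Section 5 we show that for large $L$ the assumption improves itself. This allows a continuation argument in Section 6. Our results are the following.

\begin{theorem}\label{main}
Let $T_0,T_1>0$ and $0<p_0<p_1$. There are constants $c,C>0$, depending only on these four numbers, with the following property. For every $\Gamma_*\ge0$ there is $L_*$ such that, for $L\ge L_*$ and $0\le\Gamma\le\Gamma_*$, the problem (\ref{eq})--(\ref{mass}) has a solution with $c\le n\le C$ and
\begin{gather}
\frac{c}{1+\Gamma}\le -J\le\frac{C}{1+\Gamma},\label{law}\\
\frac{c\,\Gamma}{1+\Gamma}\le\sigma_0\le\frac{C\,\Gamma}{1+\Gamma},\qquad
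\int_x^L\!\!\int F^B\,dv\,dx'\le C\,\Gamma\,e^{-cx/(1+\Gamma)} .\label{conf}
\end{gather}
If $T_0=T_1$, these estimates hold for every solution as soon as $L\ge C(1+\Gamma)$.
\end{theorem}

\begin{theorem}\label{limit}
Fix $\Gamma\ge0$, let $L_j\to\infty$, and let $(F^A_j,F^B_j)$ be the solutions constructed in Theorem \ref{main}. Along a subsequence the fluxes converge to a number $J_\infty$ satisfying (\ref{law}), and the following holds.

\smallskip\noindent
1) In $L^1([0,1]\times\R^3)$ we have $F_j^B(L_jX,v)\to0$ and $F^A_j(L_jX,v)\to\cM(X,v)$, where $\cM$ is a Maxwellian with mass flux $J_\infty$. It is constant in $X$, except possibly for one standing shock. There is $\Gamma_0$, depending only on the wall data, such that $\cM$ is constant and subsonic if $\Gamma\ge\Gamma_0$.

\smallskip\noindent
2) In the variable $x$, the pair $(F^A_j,F^B_j)$ converges in $L^1_{\rm loc}$ to a solution of (\ref{eq}) on the half-line. This solution satisfies (\ref{bc}) at $x=0$ and contains the whole amount $\Gamma$ of the gas $B$. As $x\to\infty$ it tends in $L^1(\R^3)$ to a Maxwellian of pure vapor with flux $J_\infty$, which equals $\cM$ if $\Gamma\ge\Gamma_0$.
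\end{theorem}

\begin{remark}
The limiting bulk state is a pure vapor for every $\Gamma$. Nevertheless, by (\ref{law}), its flux is at least $c$ in absolute value for $\Gamma=0$, and less than $c/2$ for $\Gamma>2C/c$. This is the ghost effect. For every $\Gamma>0$, the gas $B$ raises the pressure emitted by the condensing wall from $p_0$ to $p_0+\sigma_0$, and $\sigma_0$ does not vanish in the limit.
\end{remark}

\begin{remark}
We do not prove uniqueness. For $T_0\ne T_1$ we do not exclude further solutions violating (\ref{law}), and for $\Gamma<\Gamma_0$ we do not exclude the shock. Molecules of different masses or diameters are not covered.
\end{remark}

\section{Balance laws}

We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. The constants never depend on $L$ or $\Gamma$, and they are uniform when $T_0$ varies in a compact subset of $(0,\infty)$. In this section they depend only on the wall temperatures and on the order of the moments involved. The norms $\|\cdot\|_p$ are taken in $v$.

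As in \cite{SAD,Br1}, we use that the sum $F$ solves the one-component problem
\begin{equation}\label{one}
\xi\,\partial_xF=Q(F,F),\qquad F=a_iM_i\ \text{ for incoming $v$ at wall $i$},\qquad a_i=p_i+\sigma_i .
\end{equation}
We put $a=\max(a_0,a_1)$ and $\nu=\nu[F]$.

\subsection{The gain term}

We have $Q^+(f,g)=Q^+(g,f)$ and $\int Q^+(f,g)\varphi\,dv=\iiint|V|fg_*\varphi(v')$. Let $\rho=(|v|^2+|v_*|^2)^{1/2}$. The three facts below are classical; see \cite{Ma}, \cite{Bo} and \cite{Li,We} respectively.

\begin{lemma}\label{gain}
(i) For $\varphi\ge0$ we have $|V|\int\varphi(\xi')\,d\omega\le\int_{-\rho}^{\rho}\varphi(z)\,dz$. In particular $\int Q^+(f,f)\,d\eta\le\|f\|_1^2$.

(ii) For $k\ge2$ we have $\int|v'|^kd\omega\le\frac{2}{k+2}\rho^k$.

(iii) $\|Q^+(f,g)\|_2\lesssim\|g\|_1\|f\|_{\dot H^{-1}}\lesssim\|g\|_1\|f\|_1^{2/3}\|f\|_2^{1/3}$.
\end{lemma}

\begin{proof}
The component $\xi'$ is uniformly distributed on a subinterval of $[-\rho,\rho]$ of length $|V|$. This gives (i). Next, $|v'|^2=\frac12\rho^2(1+\lambda t)$ with $0\le\lambda\le1$ and $t$ uniform on $[-1,1]$. By convexity the average in (ii) is largest for $\lambda=1$, where it equals the stated bound.

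For (iii), Minkowski's inequality and translation invariance reduce the first estimate to $g=\delta_0$. For $r>0$ and $|e|=1$ we have $Q^+(f,\delta_0)(re)=(\pi r)^{-1}\int_{w\cdot e=r}f$. Plancherel's theorem in $r$ gives $\|Q^+(f,\delta_0)\|_2^2\lesssim\int|\hat f(z)|^2|z|^{-2}dz$. The second estimate follows by splitting this integral at $|z|=(\|f\|_2/\|f\|_1)^{2/3}$.
\end{proof}

\subsection{The moments}

Set
\[
m_k=\int|v|^kF\,dv,\qquad Y=\int|\xi|F\,dv,\qquad P=\int\xi^2F\,dv,\qquad E=\int\xi|v|^2F\,dv,\qquad u=\frac Jn .
\]
The fluxes $J,P,E$ are constant in $x$, and $|J|\le Y\le(nP)^{1/2}$. By Duhamel's formula, $F$ dominates the attenuated wall Maxwellians. Hence $F(x,v)$ is bounded below by an almost everywhere positive function of $v$, which may depend on the solution. The mean transverse velocity is zero, so Jensen's inequality gives
\begin{equation}\label{nu}
\nu(v)\ge n|v-ue_1|\ge n|\eta|,\qquad e_1=(1,0,0).
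\end{equation}

The total outgoing fluxes of mass and energy equal the incoming ones. Thus $\int|\xi|(1+|v|^2)F\,dv\lesssim a$ at both walls. The incoming halves give $P\ge a_i/2$, and $P^2\le Y\int|\xi|^3F\,dv$. It follows that
\begin{equation}\label{walls}
P\asymp Y(0)\asymp Y(L)\asymp a,\qquad |J|+|E|\lesssim a .
\end{equation}
If $J\le0$, the outgoing mass flux at $x=L$ is $\lesssim a_1$, so $P\lesssim a_1+(a_1a)^{1/2}$. Therefore
\begin{equation}\label{a1}
J\le0\quad\Longrightarrow\quad a\lesssim a_1 .
\end{equation}

As in \cite{AN} we shall use the mass variable $s=\int_0^xn\,dx'\in[0,S]$. Let $d(s)=\min(s,S-s)$ be the distance to the walls in this variable.

\begin{lemma}\label{point}
For $k\ge1$ and all $s$,
\[
m_k(s)\lesssim a\,e^{-d(s)/4}+\int_0^Se^{-|s-s'|/4}m_k(s')\,ds' .
\]
\end{lemma}

\begin{proof}
We treat $\xi>0$, the other half-space being symmetric. Consider first the region $|\eta|\ge\xi$. By (\ref{nu}),
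\[
F(s,v)\le a_0M_0e^{-s}+\int_0^s\xi^{-1}e^{-(s-s')|\eta|/\xi}\,\frac{Q^+(F,F)}{n}(s',v)\,ds' .
\]
For $t\ge1$ and $\ell>0$ we have $te^{-t\ell}\le e^{-\ell/2}\min(t,1/\ell)$. Hence in this region, for $|v'|\le\rho$,
\[
|v'|^k\,\xi'^{-1}e^{-\ell|\eta'|/\xi'}\le\sqrt2\,\rho^{k-1}e^{-\ell/2}\min(\rho/\xi',1/\ell).
\]
By Lemma \ref{gain}(i), the $\omega$-average of the right side, multiplied by $|V|$, is $\lesssim\rho^k\Theta(\ell)$. Here $\Theta(\ell)=e^{-|\ell|/2}(1+\log_+|\ell|^{-1})$. Since $\iint\rho^kFF_*\lesssim nm_k$, the region contributes $\lesssim ae^{-s}+\Theta*m_k$.

The region $|\eta|<\xi$ contributes at most $\sqrt2\,Z$, where $Z=\int_{\xi>0}\xi|v|^{k-1}F\,dv$. We have $dZ/ds\lesssim m_k$, $Z\le m_k$ and $Z(0)\lesssim a$. If $s<1$ we integrate from $0$. Otherwise we integrate from $s'$ and average over $s'\in[s-1,s]$. In both cases $Z\lesssim ae^{-s}+\Theta*m_k$.

Thus $m_k\lesssim ae^{-d}+\Theta*m_k$. We iterate this once and use $\Theta*\Theta(\ell)\lesssim e^{-|\ell|/4}$, which holds because $e^{|\ell|/4}\Theta\in L^2$.
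\end{proof}

In particular, all the moments of a solution are bounded in $x$.

\subsection{The entropy production}

Let
\[
H=\int\xi F\log F\,dv,\qquad D=\frac14\iiint|V|(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*},\qquad \cD=\frac Dn .
\]
Then $dH/dx=-D$. To justify this, write $Q^+=Q^+(F,F)$ and note that $FQ^+$ is integrable by Lemma \ref{gain}(iii). Hence $\int|\xi|F^2dv$ is finite for every $x$, and $Q^+\log_+F$ and $\nu F|\log F|$ are integrable. The remaining term $Q^+\log_-F$ has a sign, so the equation for $F\log F$ shows that it is integrable too.

Write $\mu_i=a_iM_i=\exp(\alpha_i-|v|^2/2T_i)$, and let
\[
\Sigma_i=\int|\xi|\Big(F\log\frac F{\mu_i}-F+\mu_i\Big)dv\ge0,\qquad\text{evaluated at wall } i .
\]
Only outgoing velocities contribute to $\Sigma_i$. Therefore
\[
H(0)-J=\alpha_0J-\frac E{2T_0}-\Sigma_0,\qquad H(L)-J=\alpha_1J-\frac E{2T_1}+\Sigma_1 .
\]
The total entropy production is thus
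\begin{equation}\label{Sigma}
\Sigma:=\Sigma_0+\Sigma_1+\int_0^LD\,dx=(\alpha_0-\alpha_1)J+\Big(\frac1{2T_1}-\frac1{2T_0}\Big)E ,
\end{equation}
and for every $x$
\begin{equation}\label{Hbound}
\alpha_1J-\frac E{2T_1}\le H(x)-J\le\alpha_0J-\frac E{2T_0} .
\end{equation}
Inequalities of this type were used for half-space problems in \cite{BGH,STG}. We have $P-a_i=\int\xi^2(F-\mu_i)\,dv$ at wall $i$, and $z\log z-z+1\ge(\sqrt z-1)^2$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{Pa}
|P-a_i|\lesssim(a\Sigma)^{1/2}.
\end{equation}

\begin{lemma}\label{obs}
Let $R=\iint|V|FF_*$. At every $x$,
\begin{equation}\label{R}
R\lesssim nY+D,\qquad \|Q(F,F)\|_1\le2(DR)^{1/2},
\end{equation}
and there is $\vartheta\in[P/n,5P/n]$ such that
\begin{equation}\label{heat}
|E-J\vartheta|\lesssim(\cD m_5)^{1/2}+|u|(\cD m_3)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(v,v_*)$ satisfy $|\psi|\le\Psi$, with $\Psi$ invariant under collisions, and put $\bar\psi=\int\psi(v',v'_*)d\omega$. Since $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$, we have
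\[
\Big|\iint|V|(\psi-\bar\psi)FF_*\Big|=\Big|\iiint|V|\psi\,(FF_*-F'F'_*)\Big|\le2D^{1/2}\Big(\iint|V|\Psi^2FF_*\Big)^{1/2}.
\]
For $\psi=|V_1|/|V|$ we have $\bar\psi=\frac12$, and we get $R\le4nY+4(DR)^{1/2}$. This is the first inequality in (\ref{R}). The second follows from $\psi=\varphi(v)$ with $|\varphi|\le1$.

Now let $w=v-ue_1$ and $U=\frac12(w+w_*)$, and put
\[
q=\int w_1|w|^2F\,dv,\qquad \Pi=\int w_1^2F\,dv,\qquad \Pi'=\int(|w|^2-3w_1^2)F\,dv .
\]
We take $|V|\psi=(U\cdot V)V_1-\frac13U_1|V|^2$, and then $|V|\psi=|V|^2-3V_1^2$. In both cases $\bar\psi=0$. The integrals $\iint|V|\psi FF_*$ equal $\frac23nq$ and $2n\Pi'$. Hence $|q|\lesssim(\cD m_5)^{1/2}$ and $|\Pi'|\lesssim(\cD m_3)^{1/2}$. Finally $E=q+u\Pi'+u(5\Pi+nu^2)$ and $P=\Pi+nu^2$, so we may take $\vartheta=5\Pi/n+u^2$.
\end{proof}

\section{Estimates for the total distribution}

In this section and the next we assume that, for some $\kappa>0$,
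\begin{equation}\label{K}
J<0,\qquad \Sigma\le\kappa|J| .
\end{equation}
The constants may now depend on $\kappa$. The scaling $F\mapsto a^{-1}F(x/a,v)$ replaces $L$ by $aL$ and preserves $\Gamma$ and (\ref{K}). We may therefore normalize $a=1$.

\begin{theorem}\label{bounds}
Assume (\ref{K}) and $a=1$. Then, for all $L>0$, all $x$ and all $k\geq1$,
\[
n\asymp Y\asymp1,\qquad m_k\lesssim1,\qquad \nu\asymp\jv,\qquad \int F\,d\eta\lesssim1,\qquad \int_{|x'-x|<1}\|F(x')\|_2^2\,dx'\lesssim1 .
\]
\end{theorem}

\begin{proof}
By (\ref{walls}), $P\asymp1$ and $Y\asymp1$ at the walls. Hence $n\gtrsim Y^2$ and $|u|\lesssim1/Y$.

\step{Step 1. Slow variation of $Y$.}
By (\ref{K}),
\begin{equation}\label{budget}
\int_0^S\cD\,ds\le\kappa|J|\le\kappa\inf Y .
\end{equation}
Since $|dY/dx|\le\|Q(F,F)\|_1$, (\ref{R}) gives
\begin{equation}\label{dY}
\Big|\frac{d\log Y}{ds}\Big|\lesssim\Big(\frac{\cD}Y\Big)^{1/2}+\frac{\cD}Y .
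\end{equation}
Therefore $|\log Y(s)-\log Y(s')|\lesssim1+|s-s'|^{1/2}$. It follows that, for fixed $\e>0$ and $r\in\R$,
\begin{equation}\label{slow}
e^{-\e d(s)}+\int_0^Se^{-\e|s-s'|}Y(s')^r\,ds'\lesssim Y(s)^r .
\end{equation}

\step{Step 2. The moments.}
We claim that
\begin{equation}\label{mk}
m_k\lesssim Y^{2-k},\qquad k\ge1 .
\end{equation}
By (\ref{nu}) and (\ref{R}), $m_1\le R/n+|J|\lesssim Y+\cD$. Lemma \ref{point}, (\ref{budget}) and (\ref{slow}) then give the case $k=1$.

Let $k\ge3$ be an integer, so that $4/(k+2)<1$. We use Lemma \ref{gain}(ii) together with
\[
\rho^k\le|v|^k+|v_*|^k+C\big(|v|^{k-1}|v_*|+|v||v_*|^{k-1}\big),\qquad m_2m_{k-1}\le m_1m_k .
\]
This yields Povzner's inequality $\int|v|^kQ(F,F)\,dv\le-c\,nm_{k+1}+Cm_1m_k$. Moreover
\[
\frac{m_1m_k}n\lesssim\frac{m_k}Y\le\e m_{k+1}+C_\e Y^{-k}m_1 .
\]
Hence $\Phi=\int\xi|v|^kF\,dv$ satisfies
\[
\frac{d\Phi}{ds}\le-c\,m_{k+1}+CY^{1-k},\qquad |\Phi|\le m_{k+1},\qquad \Phi(0)\le C,\qquad \Phi(S)\ge-C .
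\]
Multiply by $e^{-\e|s-s_0|}$, with $\e\le\min(c/2,1/4)$, and integrate by parts. By (\ref{slow}),
\[
\int_0^Se^{-\e|s-s_0|}m_{k+1}\,ds\lesssim Y(s_0)^{1-k}.
\]
Lemma \ref{point} gives (\ref{mk}) for $m_{k+1}$. The other orders follow by interpolation.

\step{Step 3. Slow molecules.}
Let $r=P/(2Y)$ and $Y_r=\int_{|\xi|>r}|\xi|F\,dv$. Since $P\le rY+(Y_rm_3)^{1/2}$, (\ref{mk}) gives $Y_r\gtrsim Y$. In particular
\begin{equation}\label{nuslow}
\nu(v)\gtrsim Y\qquad\text{for }|\xi|\le r/2 .
\end{equation}
As in \cite{AN}, we control small velocities by the entropy production. For $0<\tau\le1/4$, let $\Omega=\{|\xi|<\tau r,\ |\xi_*|>r\}$ and $n_\tau=\int_{|\xi|<\tau r}F\,dv$. On $\Omega$ we have $|V|\ge r/2$. By Lemma \ref{gain}(i) and (\ref{mk}),
\[
\iint_\Omega|V|FF_*\gtrsim Yn_\tau,\qquad
\iiint_\Omega|V|F'F'_*\le2\tau r\iint_{|V|\ge r/2}FF_*\le4\tau R\lesssim\tau nY .
\]
We apply the inequality
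\[
y\le\tau^{-1/2}z+\frac{4}{|\log\tau|}(y-z)\log\frac yz
\]
to $y=FF_*$ and $z=F'F'_*$. This gives $n_\tau\lesssim\tau^{1/2}n+D/(Y|\log\tau|)$. Also $n\le n_\tau+Y/(\tau r)$. Choosing $\tau$ small, we obtain for every $\e>0$
\begin{equation}\label{nD}
n\le C_\e Y^2+\e D/Y .
\end{equation}

\step{Step 4. Bounds for $Y$.}
Where the temperature does not match $E/J$, there is a heat flux, and hence entropy is produced. We use this in the manner of Modica and Mortola \cite{MM}.

Take $\e=1$ in (\ref{nD}). If $n>2C_1Y^2$, then $\cD\ge Y/2$, and so
\begin{equation}\label{JD}
|J|\lesssim(\cD Y)^{1/2}.
\end{equation}
If $n\le2C_1Y^2$, then $c_1\le\vartheta Y^2\le c_2$ for two positive constants. Suppose that $Y$ lies outside the set
\[
\mathcal W=\{y>0:\ c_1/2\le y^2E/J\le2c_2\}.
\]
Then $|E-J\vartheta|\gtrsim|J|Y^{-2}$. On the other hand $|E-J\vartheta|\lesssim\cD^{1/2}Y^{-3/2}$, by (\ref{heat}) and (\ref{mk}). Thus (\ref{JD}) holds in this case too.

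By (\ref{dY}), (\ref{JD}) and $|J|\le Y$, we conclude that
\[
\Big|\frac{d\log Y}{ds}\Big|\lesssim\frac{\cD}{|J|}\qquad\text{wherever }Y\notin\mathcal W .
\]
The integral of $\cD/|J|$ is at most $\kappa$. The set $\log\mathcal W$ is empty or an interval of length $\frac12\log(4c_2/c_1)$. Hence the oscillation of $\log Y$ is bounded, and $Y\asymp1$. It follows that $m_k\lesssim1$ for $k\ge1$, that $n\gtrsim1$, and that $r\asymp1$.

\step{Step 5. The density.}
Let $N=\sup n$ and $\delta=2\sup Y/N$. We may assume that $N$ is so large that $\delta\le\inf r/2$. For $|\xi|<\delta$, Duhamel's formula, (\ref{nuslow}) and Lemma \ref{gain}(i) give
\begin{equation}\label{marg}
\int F(x,v)\,d\eta\le C+\int_0^L|\xi|^{-1}e^{-c|x-x'|/|\xi|}\,n(x')^2\,dx' .
\end{equation}
The function $\Lambda(t)=\int_0^1z^{-1}e^{-c|t|/z}dz$ is integrable, and decreasing in $|t|$. The velocities with $|\xi|\ge\delta$ contribute at most $Y/\delta\le N/2$ to $n$. Therefore
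\[
\frac12\le\frac CN+2\sup_x\int_0^L\Lambda\Big(\frac{x-x'}\delta\Big)n(x')\,dx' .
\]
We use $n\le N$ for $|x-x'|<\tau\delta$, and (\ref{nD}) elsewhere. Since $N\delta\lesssim1$ and $\int D\,dx\lesssim1$, the last integral is
\[
\lesssim\int_{|t|<\tau}\Lambda(t)\,dt+\e\Lambda(\tau)+C_\e\delta .
\]
Choosing first $\tau$ and then $\e$ small, we obtain $N\lesssim1$.

\step{Step 6. The collision frequency.}
It remains to exclude cold beams. Let $b(x)=\int|v-ue_1|F\,dv$ and $\beta=\inf b$. Then $0<\beta\lesssim1$. By (\ref{nu}) and the triangle inequality, $b\le2\nu$. Hence $\nu\gtrsim\beta\jv$, and Lemma \ref{gain}(iii) gives
\[
\frac d{dx}\int\xi F^2dv\le C\|F\|_2^{4/3}-c\beta\int\jv F^2dv\le C\beta^{-2}-c'\beta\int\jv F^2dv .
\]
We integrate against $e^{-c'\beta|x-x_0|/2}$, as in Step 2. Then we treat $\int_{\pm\xi>0}|\xi|F^2dv$ as we treated $Z$ in Lemma \ref{point}. The result is
\begin{equation}\label{L2}
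\int_{|x'-x|<1}\!\int\jv F^2\,dv\,dx'+\int|\xi|F(x,v)^2\,dv\lesssim\beta^{-4}.
\end{equation}

Suppose that $\beta$ is small, and take a point where $b\le2\beta$. There $Y\le b+|J|$, so $|J|\gtrsim1$. Put $Y_\pm=\int_{\pm\xi>0}|\xi|F\,dv$ and $H_\pm=\int_{\pm\xi>0}|\xi|F\log F\,dv$. Since $u<0$, we have $Y_+\le b$ and $Y_-\ge|J|$. Jensen's inequality and (\ref{L2}) give
\[
H_+\le Y_+\log\big(C\beta^{-4}/Y_+\big)\le C .
\]
For $H_-$ we use $F\log F\ge F\psi-e^\psi$, with $\psi=-\frac32\log\beta-\beta^{-1/2}|v-ue_1|$. We have $\int|\xi|e^\psi dv\lesssim1$, and $\int|\xi||v-ue_1|F\,dv\lesssim b^{1/2}$ by the Cauchy--Schwarz inequality. Hence
\[
H_-\ge\tfrac32|J|\log(1/\beta)-C .
\]
But $H_+-H_-=H\ge-C$, by (\ref{Hbound}), $J<0$ and $\alpha_1\le C$. Therefore $\beta\gtrsim1$, and $\nu\asymp\jv$. The $L^2$ bound follows from (\ref{L2}). Finally (\ref{marg}) now holds for all $\xi\neq0$, and gives $\int F\,d\eta\lesssim1$.
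\end{proof}

\section{The noncondensable gas}

\subsection{A monotone flux}

This subsection does not use (\ref{K}). Let $h=F^B/F\in[0,1]$ be the concentration. Its incoming values are $\chi_i=\sigma_i/a_i$, so that $a_i=p_i/(1-\chi_i)$. Moreover $\int\xi Fh\,dv=0$ for all $x$. Define
\[
\bar h=\frac1n\int Fh\,dv,\qquad \tilde h=h-\bar h,\qquad W=\int\xi Fh^2\,dv .
\]

\begin{lemma}\label{mono}
Every solution satisfies
\begin{equation}\label{W}
-\frac{dW}{dx}\ge\frac12\int\nu F\tilde h^2\,dv,\qquad -J\chi_1^2\le W(L)\le W(0)\le-J\chi_0^2 .
\end{equation}
In particular, if $J<0$ then $a_1/a_0\le p_1/p_0$. If $T_0=T_1$, every solution satisfies (\ref{K}) with $\kappa=\log(p_1/p_0)$.
\end{lemma}

\begin{proof}
We have $\xi\partial_x(Fh^2)=2hQ(F^B,F)-h^2Q(F,F)$. The weak form of $Q$ gives
\[
-\frac{dW}{dx}=\iiint|V|FF_*\big(h(v')-h\big)^2\ge\frac14\iint|V|FF_*(h-h_*)^2 .
\]
For the inequality we compare both $h$ and $h_*$ with $h(v')$, and use the symmetry in $v,v_*$. The last double integral equals
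\[
2\int\nu F\tilde h^2\,dv-2\iint|v-v_*|\,F\tilde h\,F_*\tilde h_* .
\]
Now $\iint|v-v_*|ff_*\le0$ whenever $\int f=0$ \cite{Sc}. Indeed, in one dimension this integral is $-2$ times the squared $L^2$ norm of the primitive of $f$, and $|V|$ is an average of $2|V\cdot\omega|$. Taking $f=F\tilde h$, we obtain the first inequality.

At wall $i$ we have $W+J\chi_i^2=\int\xi F(h-\chi_i)^2dv$, and only outgoing velocities contribute. This proves the rest of (\ref{W}). If $J<0$, it follows that $\chi_1\le\chi_0$, that is, $a_1/a_0\le p_1/p_0$.

Let $T_0=T_1$, so that $\Sigma=J\log(a_0/a_1)$. If $J>0$, then (\ref{W}) gives $a_1/a_0\ge p_1/p_0>1$, contradicting $\Sigma\ge0$. If $J=0$, then $a_0=a_1$ by (\ref{Pa}), and $\tilde h=0$ by (\ref{W}). The equation then gives $\partial_xh=0$. Hence $\chi_0=\chi_1$ and $p_0=p_1$, which is excluded. Thus $J<0$ and $\Sigma\le|J|\log(p_1/p_0)$.
\end{proof}

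\subsection{The layer at the condensing wall}

From now on the constants may also depend on $p_0$ and $p_1$.

\begin{theorem}\label{layer}
There is $C_\kappa\geq1$ such that every solution satisfying (\ref{K}) and $L\ge C_\kappa(1+\Gamma)$ has $a_0\asymp a_1\asymp1$. It satisfies the bounds of Theorem \ref{bounds}, as well as (\ref{law}) and (\ref{conf}), with constants depending only on $\kappa$ and the wall data.
\end{theorem}

\begin{proof}
Let $K=\int\jv F\tilde h^2dv$. Since the flux of $F^B$ vanishes,
\begin{equation}\label{Wid}
\int\xi F\tilde h\,dv=|J|\bar h,\qquad W=\int\xi F\tilde h^2\,dv+|J|\bar h^2 .
\end{equation}

\step{Step 1. The wall pressures.}
Normalize $a=1$, so that the width becomes $aL\ge p_1L$. By Theorem \ref{bounds} and Lemma \ref{mono},
\begin{equation}\label{KW}
K\lesssim-\frac{dW}{dx},\qquad W\ge0,\qquad \int K\,dx\lesssim\chi_0^2|J|,\qquad \int\bar h\,dx\asymp\Gamma .
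\end{equation}
Integrating $|J|\chi_1^2\le W\le K+|J|\bar h$ over the slab gives $\chi_1^2L\lesssim1+\Gamma$. For $C_\kappa$ large we obtain $\chi_1\le\frac12$, so $a_1\le2p_1$. By (\ref{a1}) and $a_i\ge p_i$, we get $a_0\asymp a_1\asymp1$. We now return to the original scale, where Theorem \ref{bounds} and (\ref{KW}) remain valid.

\step{Step 2. Exponential decay.}
By (\ref{Wid}), $J^2\bar h^2\lesssim K$. Since $|J|\lesssim1$, it follows that $|J|W\lesssim K\lesssim-dW/dx$. Hence $W(x)\le\chi_0^2|J|e^{-c|J|x}$, and
\[
\int_x^L\bar h^2\,dx'\lesssim J^{-2}W(x)\le\chi_0^2|J|^{-1}e^{-c|J|x}.
\]
We apply the Cauchy--Schwarz inequality on consecutive intervals of length $1/|J|$, and sum. This gives
\begin{equation}\label{decay}
\int_x^L\bar h\,dx'\lesssim\chi_0|J|^{-1}e^{-c|J|x/2},\qquad\text{in particular}\quad\Gamma|J|\lesssim\chi_0 .
\end{equation}

\step{Step 3. The thickness of the layer.}
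We prove the converse bound
\begin{equation}\label{thick}
\chi_0\lesssim\Gamma\,(|J|+1/L).
\end{equation}
For $\xi>0$ we have $F^B\ge\sigma_0M_0e^{-C\jv x/\xi}$. Integration over $0\le x\le1$ gives $\chi_0\lesssim\Gamma$. It therefore suffices to prove (\ref{thick}) when $|J|$ is below a small constant.

In that case $Y_+=\frac12(Y+J)\gtrsim1$. Let $\hat h=Y_+^{-1}\int_{\xi>0}\xi Fh\,dv$. Then $\hat h(0)=\chi_0$, $|\hat h-\bar h|\lesssim K^{1/2}$, and
\[
Y_+\Big|\frac{d\hat h}{dx}\Big|=\Big|\int_{\xi>0}Q\big((h-\hat h)F,F\big)\,dv\Big|\le2\int\nu F|h-\hat h|\,dv\lesssim K^{1/2}.
\]
By (\ref{KW}), $|\hat h(x)-\chi_0|\lesssim\chi_0(x|J|)^{1/2}$. Take $\ell=\min(L,\e/|J|)$. For $\e$ small, and then $|J|$ small, we have $\ell\ge1$ and
\[
\Gamma\gtrsim\int_0^\ell\bar h\,dx\ge\chi_0\ell\Big(1-C(\ell|J|)^{1/2}-C(|J|/\ell)^{1/2}\Big)\ge\frac12\chi_0\ell .
\]
This proves (\ref{thick}).

\step{Step 4. The flux.}
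From $|J|\lesssim1$ and $\Gamma|J|\lesssim\chi_0\le1$ we get the upper bound in (\ref{law}). By (\ref{Pa}), (\ref{K}) and (\ref{thick}),
\[
p_1-p_0\le a_1-a_0+a_0\chi_0\lesssim|J|^{1/2}+\Gamma|J|+\Gamma/L .
\]
For $C_\kappa$ large the last term is absorbed by the left side, and the lower bound in (\ref{law}) follows. Then $1/L\lesssim|J|$, so (\ref{decay}) and (\ref{thick}) give $\chi_0\asymp\Gamma|J|$. Together with (\ref{decay}), this is (\ref{conf}).
\end{proof}

\section{The bulk}

A Maxwellian with density $n$, velocity $ue_1$ and temperature $\theta$ has the fluxes
\begin{equation}\label{flux}
J=nu,\qquad P=n(u^2+\theta),\qquad E=J(u^2+5\theta),\qquad H=J\Big(\log\frac n{(2\pi\theta)^{3/2}}-\frac32\Big).
\end{equation}

\begin{lemma}\label{comp}
Let $f_j\ge0$ be rotationally invariant about the $\xi$-axis, and bounded in $L^2$ and in every $L^1(\jv^kdv)$. Assume that $\nu[f_j]\ge c>0$ and $D(f_j)\to0$. Then a subsequence converges in every $L^1(\jv^kdv)$ to a Maxwellian, and the fluxes $J,P,E,H$ converge to those of the limit.
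\end{lemma}

\begin{proof}
Along a subsequence $f_j\rightharpoonup f$ in $L^2$. By the moment bounds, $\nu[f_j]\to\nu[f]$ and $\hat f_j\to\hat f$ pointwise. Thus $f_j\to f$ in $\dot H^{-1}$. By Lemma \ref{gain}(iii),
\[
Q^+(f_j,f_j)-Q^+(f,f)=Q^+(f_j-f,f_j+f)\to0\quad\text{in }L^2 .
\]
Also $Q(f_j,f_j)\to0$ in $L^1$, by (\ref{R}). Since $f_j=(Q^+-Q)(f_j,f_j)/\nu[f_j]$, a further subsequence converges almost everywhere. The $L^2$ and moment bounds give the uniform integrability of $\jv^kf_j$ and of $\xi f_j\log f_j$. Finally $f\ne0$, and $D(f)=0$ by Fatou's lemma. Hence $f$ is a Maxwellian \cite{CIP}.
\end{proof}

\begin{theorem}\label{improve}
There is $\kappa_0\ge\log(p_1/p_0)$, depending only on the wall data, with the following property. For all $\kappa$ and $\Gamma_*$ there is $L_*$ such that every solution with $L\ge L_*$ and $\Gamma\le\Gamma_*$ which satisfies (\ref{K}) has $\Sigma\le\kappa_0|J|$. The numbers $\kappa_0$ and $L_*$ are uniform for $T_0$ in a compact interval.
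\end{theorem}

\begin{proof}
Consider a sequence of such solutions with $L_j\to\infty$. By Theorem \ref{layer} we may assume that $T_0,a_0,a_1,J,P,E$ converge, and the limit of $J$ is negative. We have $\int D\,dx\lesssim1$ and $\int\|F\|_2^2dx\lesssim L_j$. So there are points $x_j$ where $D\lesssim1/L_j$ and $\|F\|_2\lesssim1$. Lemma \ref{comp} provides a Maxwellian which has the limiting fluxes and satisfies (\ref{Hbound}).

Put $\mathsf e=E/J=u^2+5\theta$. We divide the left inequality in (\ref{Hbound}) by $J<0$ and use (\ref{flux}). This gives
\[
\frac{\mathsf e}{2T_1}\le\frac52+\log\frac{a_1\theta^{3/2}}{nT_1^{5/2}} .
\]
Now $\theta\le\mathsf e$ and $n\mathsf e\ge P\ge a_1/2$. Hence
\[
\frac{\mathsf e}{2T_1}\le\frac52+\log2+\frac52\log\frac{\mathsf e}{T_1},
\]
and so $0<\mathsf e\le e_0T_1$, with an absolute constant $e_0$. By (\ref{Sigma}) and Lemma \ref{mono},
\[
\lim\frac\Sigma{|J|}\le\log\frac{p_1}{p_0}+\frac52\Big|\log\frac{T_0}{T_1}\Big|+\frac{e_0}2\Big|\frac{T_1}{T_0}-1\Big| .
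\]
The right side does not depend on $\kappa$ or $\Gamma_*$. Let $\kappa_0$ exceed its maximum over the allowed $T_0$ by $1$. The assertion follows by contradiction.
\end{proof}

\section{Existence and continuum limit}

\subsection{The fixed point problem}

We use the following theorem of Browder \cite{Bw}. Let $\mathcal K$ be a nonempty closed convex subset of a Banach space, and let $\mathcal T:[0,1]\times\mathcal K\to\mathcal K$ be continuous with relatively compact range. Then the set $\{(t,z):\mathcal T(t,z)=z\}$ has a connected subset which meets both $t=0$ and $t=1$.

Let $\kappa_0$ be given by Theorem \ref{improve}, for all temperatures of wall $0$ between $T_1$ and $T_0$. Take $\kappa=2\kappa_0$, and let $L$ be so large that Theorems \ref{layer} and \ref{improve} apply for $\Gamma\le\Gamma_*$. We write the problem on $0\le X\le1$, as
\[
\xi\partial_XF^\alpha=\lambda Q(F^\alpha,F),\qquad \iint F^B\,dv\,dX=\gamma .
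\]
The parameters follow a path indexed by $t\in[0,1]$. In the first stage both walls have temperature $T_1$, $\gamma=0$, and $\lambda$ increases from $0$ to $L$. In the second stage $\lambda=L$, the temperature of wall $0$ moves to $T_0$, and $\gamma$ increases to $\Gamma/L$. We regard $\Sigma$ as defined by the right side of (\ref{Sigma}).

There is $N\geq2$ such that every solution along this path with $J<0$ and $\Sigma\le2\kappa_0|J|$ satisfies
\begin{equation}\label{good}
a_i\le\frac N2,\qquad \int\jv F\,dv\le\frac N2,\qquad \nu\ge\frac{2\jv}N,\qquad -J\ge\frac1N,\qquad \Sigma\le\kappa_0|J| .
\end{equation}
In the second stage this follows from Theorems \ref{layer} and \ref{improve}. In the first stage $a_i=p_i$ and $\Sigma=|J|\log(p_1/p_0)$, and it follows from Theorem \ref{bounds} and (\ref{Pa}). For $\lambda=0$ the solution is explicit and satisfies (\ref{good}) for $N$ large.

We split the molecules according to the wall from which they last came. Let $z=(G_0,G_1,a_0,a_1)$, with $G_i\ge0$ and $a_i\in[p_i,N]$. Put
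\[
G=G_0+G_1,\qquad \zeta(X)=\min\Big(1,\frac{N}{\int\jv G\,dv}\Big),\qquad \tilde\nu=\max\Big(\nu[\zeta G],\frac{\jv}N\Big).
\]
Let $F_i$ solve
\begin{equation}\label{lin}
\xi\partial_XF_i+\lambda\tilde\nu F_i=\lambda Q^+(\zeta G_i,\zeta G),
\end{equation}
with incoming data $a_iM_i$ at wall $i$ and $0$ at the other wall. Let $I_i=\iint F_i\,dv\,dX$, and let $j_i$ be the outgoing flux of $F_i$ at the wall opposite to $i$. These four numbers are bounded below by a positive constant, because $\tilde\nu\lesssim N\jv$. Define
\[
(\chi_0,\chi_1)=\frac{\gamma\,(j_1,j_0)}{j_1I_0+j_0I_1},\qquad \hat a_i=\min(N,\,p_i+a_i\chi_i),\qquad \mathcal T(t,z)=(F_0,F_1,\hat a_0,\hat a_1).
\]

\begin{lemma}\label{map}
There is a nonempty closed convex set $\mathcal K\subset L^1([0,1]\times\R^3)^2\times\R^2$ on which $\mathcal T$ satisfies the hypotheses of Browder's theorem. Moreover $F=F_0+F_1$ depends continuously on $(t,z)$ in the norm $\sup_X\|\jv F(X)\|_1$, and its fluxes $J$ and $E$ at $X=0$ are continuous.
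\end{lemma}

\begin{proof}
In this proof the constants may depend on $N$ and $L$. The Duhamel kernel of (\ref{lin}) is supported on one side of the diagonal. It is at most
\begin{equation}\label{kernel}
\lambda|\xi|^{-1}\exp\big(-\lambda\jv|X-X'|/(N|\xi|)\big),
\end{equation}
whose integral over a half-line is at most $N/\jv$. Lemma \ref{gain}(iii) therefore gives $\|F\|_{L^2}\le C+C\|G\|_{L^2}^{1/3}$.

By Lemma \ref{gain}(ii), the bound $\int\jv\zeta G\,dv\le N$, and interpolation of the lower moments,
\[
\iint|v|^{k+1}F\le C_k+N\iint|v|^kQ^+(\zeta G,\zeta G)\le C_k'+\frac{8N^2}{k+2}\iint|v|^{k+1}G .
\]
We let $\mathcal K$ consist of the $z$ as above, with rotationally invariant $G_i$, such that $\|G\|_{L^2}\le A$ and $\iint|v|^{k+1}G\le2C'_k$ for all integers $k\ge16N^2$. For $A$ large, $\mathcal K$ is invariant.

We have $\nabla_vQ^+(f,g)=Q^+(\nabla f,g)+Q^+(\nabla g,f)$. By Lemma \ref{gain}(iii), the right side of (\ref{lin}) is thus bounded in $L^2_XH^1_v$. Also $\tilde\nu$ is uniformly Lipschitz in $v$. By Duhamel's formula, $F_i$ is bounded in $H^1_{X,v}$ on $\{|\xi|>\delta,\ |v|<1/\delta\}$ for each $\delta>0$. The mass outside this set is uniformly small as $\delta\to0$, by the $L^2$ and moment bounds. Hence the range of $\mathcal T$ is relatively compact.

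Let $(t_j,z_j)$ converge. The moment bounds imply that $\zeta G_i$ and $Q^+(\zeta G_i,\zeta G)$ converge in $L^1(\jv^kdv\,dX)$ for every $k$, and that $\tilde\nu/\jv$ converges in $L^1_XL^\infty_v$. By Duhamel's formula, $F_i(X)$ converges in $L^1(\{|\xi|>\delta\},\jv^kdv)$, uniformly in $X$. Lemma \ref{gain}(i) gives $\int\jv Q^+(\zeta G,\zeta G)\,d\eta\le N^2$, so $\int\jv F\,d\eta\le C$ by (\ref{kernel}). Moreover $\int|\xi||v|^4F\,dv\le C$ by (\ref{lin}). Thus the slab $|\xi|\le\delta$ contributes uniformly little to $\int\jv F\,dv$ and to the fluxes. All the continuity statements follow.
\end{proof}

Suppose that at a fixed point $a_i<N$, $\sup_X\int\jv F\,dv<N$ and $\nu[F]\ge\jv/N$. Then $\xi\partial_XF_i=\lambda Q(F_i,F)$ and $a_i(1-\chi_i)=p_i$. In particular $\chi_i<1$. The mass fluxes of $F_0$ and $F_1$ are the constants $j_0$ and $-j_1$. Therefore
\begin{equation}\label{sol}
F^A=(1-\chi_0)F_0+(1-\chi_1)F_1,\qquad F^B=\chi_0F_0+\chi_1F_1
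\end{equation}
is a solution: $F^A$ has incoming data $p_iM_i$, while $F^B$ has zero flux and total mass $\gamma$.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal Z$ be the connected set of fixed points given by Browder's theorem. Let $\mathcal G\subset\mathcal Z$ consist of the points satisfying (\ref{good}). At $t=0$ the only fixed point is the explicit collisionless solution, so $\mathcal G$ is not empty. By Lemma \ref{map}, $\mathcal G$ is closed.

It is also open in $\mathcal Z$. Indeed, by Lemma \ref{map} the cutoffs are inactive at all fixed points near a point of $\mathcal G$. These points give solutions (\ref{sol}) with $J<0$ and $\Sigma\le2\kappa_0|J|$, which satisfy (\ref{good}).

Hence $\mathcal G=\mathcal Z$. At $t=1$ we obtain a solution of (\ref{eq})--(\ref{mass}) satisfying (\ref{K}) with $\kappa=\kappa_0$. Theorem \ref{layer} gives the estimates, with constants depending only on the wall data. If $T_0=T_1$, Theorem \ref{layer} applies to every solution, by Lemma \ref{mono}.
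\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
We may assume that $a_0,a_1,J,P,E$ converge. By (\ref{flux}), the velocity of a Maxwellian with the limiting fluxes solves $E=5Pu-4Ju^2$, and it determines the Maxwellian. So there are at most two such Maxwellians. If there are two, they form a Rankine--Hugoniot pair: one is supersonic, the other is subsonic, and the subsonic one has strictly larger specific entropy. In particular they have different values of $H$.

1) Clearly $F^B_j(L_jX,v)\to0$ in $L^1$, since its norm is $\Gamma/L_j$. The functions $H_j(L_jX)$ are nonincreasing, and bounded by (\ref{Hbound}). Also $\int_0^1D_j(L_jX)\,dX\to0$. Along a subsequence, for almost every $X$, we thus have $H_j(L_jX)\to H_\infty(X)$ and $D_j(L_jX)\to0$.

The integrals $\int_0^1\|F_j(L_jX)\|_2^2\,dX$ are bounded. By Fatou's lemma and Lemma \ref{comp}, for almost every $X$ the value $H_\infty(X)$ belongs to one of the two Maxwellians. Call it $\cM(X)$. Since $H_\infty$ is monotone, $\cM$ has at most one jump. The entropy increases across this jump in the direction of the flow, so it is a shock.

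For fixed $A$, Lemma \ref{comp} shows that
\[
\mathbf 1_{\{\|F_j(L_jX)\|_2\le A\}}\,\|F_j(L_jX)-\cM(X)\|_1\to0\qquad\text{for almost every }X .
\]
The set where $\|F_j(L_jX)\|_2>A$ has measure $\lesssim A^{-2}$, and the densities are bounded. The convergence in $L^1$ follows.

A sonic or supersonic Maxwellian has $u^2\ge\frac53\theta$, hence $J^2\ge\frac58nP$. The product $nP$ is bounded below in terms of the wall data alone. By (\ref{law}), such a limit is impossible when $\Gamma$ exceeds some $\Gamma_0$.

2) By Theorem \ref{bounds}, $\nu\gtrsim\jv$, and the gain terms are bounded in $L^2_xH^1_v$ on every unit interval. As in Lemma \ref{map}, Duhamel's formula shows that $F_j^A$ and $F_j^B$ are bounded in $H^1$ on compact subsets of $[0,\infty)\times\{\xi\ne0\}$. A subsequence converges in $L^1_{\rm loc}$. By the moment bounds the limit solves (\ref{eq}) and satisfies (\ref{bc}) at $x=0$. It contains the amount $\Gamma$ of the gas $B$, by (\ref{conf}). It inherits the bounds of Theorem \ref{bounds}, and $\int_0^\infty D\,dx<\infty$ by Fatou's lemma. Hence $H$ has a limit as $x\to\infty$.

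The equation and the bound $\int F\,d\eta\lesssim1$ show that $F^A$ and $F^B$ are uniformly continuous functions of $x$ with values in $L^1(\R^3)$. In particular $F^B(x)\to0$. Fix $\tau\in(0,1)$ and let $x_j\to\infty$. There are points $x_j'\in[x_j,x_j+\tau]$ with $D(x'_j)\to0$ and $\|F(x'_j)\|_2^2\lesssim1/\tau$. By Lemma \ref{comp}, $F(x_j')$ tends to the unique Maxwellian with the fluxes $J_\infty,P,E,H(\infty)$. Letting $\tau\to0$, we obtain the same limit for $F(x_j)$. For $\Gamma\ge\Gamma_0$ this Maxwellian is subsonic, and so it equals $\cM$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ATK} K. Aoki, S. Takata and S. Kosuge, Vapor flows caused by evaporation and condensation on two parallel plane surfaces: effect of the presence of a noncondensable gas, Phys. Fluids 10 (1998), 1519--1533.

\bibitem{ATT} K. Aoki, S. Takata and S. Taguchi, Vapor flows with evaporation and condensation in the continuum limit: effect of a trace of noncondensable gas, Eur. J. Mech. B Fluids 22 (2003), 51--71.

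\bibitem{AN} L. Arkeryd and A. Nouri, The stationary Boltzmann equation in the slab with given weighted mass for hard and soft forces, Ann. Scuola Norm. Sup. Pisa 27 (1998), 533--556; $L^1$ solutions to the stationary Boltzmann equation in a slab, Ann. Fac. Sci. Toulouse 9 (2000), 375--413.

\bibitem{Ba} H. Babovsky, Macroscopic limit for an evaporation-condensation problem, Preprint M 15/06, TU Ilmenau, 2015.

\bibitem{Be} N. Bernhoff, Half-space problem for the discrete Boltzmann equation: condensing vapor flow in the presence of a non-condensable gas, J. Stat. Phys. 147 (2012), 1156--1181.

\bibitem{BG} N. Bernhoff and F. Golse, On the boundary layer equations with phase transition in the kinetic theory of gases, Arch. Ration. Mech. Anal. 240 (2021), 51--98.

\bibitem{Bo} A. V. Bobylev, Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems, J. Stat. Phys. 88 (1997), 1183--1214.

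\bibitem{BGH} A. V. Bobylev, R. Grzhibovskis and A. Heintz, Entropy inequalities for evaporation/condensation problem in rarefied gas dynamics, J. Stat. Phys. 102 (2001), 1151--1176.

\bibitem{Bw} F. E. Browder, On continuity of fixed points under deformations of continuous mappings, Summa Brasil. Math. 4 (1960), 183--191.

\bibitem{Br1} S. Brull, The stationary Boltzmann equation for a two-component gas in the slab, Math. Methods Appl. Sci. 31 (2008), 153--178.

\bibitem{Br2} S. Brull, The stationary Boltzmann equation for a two-component gas in the slab with different molecular masses, Adv. Differential Equations 15 (2010), 1103--1124.

\bibitem{Br3} S. Brull, Problem of evaporation-condensation for a two component gas in the slab, Kinet. Relat. Models 1 (2008), 185--221.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.

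\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, J. Math. Kyoto Univ. 34 (1994), 391--427.

\bibitem{LY} T.-P. Liu and S.-H. Yu, Invariant manifolds for steady Boltzmann flows and applications, Arch. Ration. Mech. Anal. 209 (2013), 869--997.

\bibitem{Ma} N. B. Maslova, Nonlinear Evolution Equations: Kinetic Approach, World Scientific, 1993.

\bibitem{MM} L. Modica and S. Mortola, Un esempio di $\Gamma^-$-convergenza, Boll. Un. Mat. Ital. B 14 (1977), 285--299.

\bibitem{Sc} I. J. Schoenberg, Metric spaces and positive definite functions, Trans. Amer. Math. Soc. 44 (1938), 522--536.

\bibitem{So} Y. Sone, Molecular Gas Dynamics, Birkh\"auser, 2007.

\bibitem{SAD} Y. Sone, K. Aoki and T. Doi, Kinetic theory analysis of gas flows condensing on a plane condensed phase: case of a mixture of a vapor and a noncondensable gas, Transport Theory Statist. Phys. 21 (1992), 297--328.

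\bibitem{STG} Y. Sone, S. Takata and F. Golse, Notes on the boundary conditions for fluid-dynamic equations on the interface of a gas and its condensed phase, Phys. Fluids 13 (2001), 324--334.

\bibitem{TAT} S. Taguchi, K. Aoki and S. Takata, Vapor flows condensing at incidence onto a plane condensed phase in the presence of a noncondensable gas. I. Subsonic condensation, Phys. Fluids 15 (2003), 689--705.

\bibitem{TA} S. Takata and K. Aoki, The ghost effect in the continuum limit for a vapor-gas mixture around condensed phases: asymptotic analysis of the Boltzmann equation, Transport Theory Statist. Phys. 30 (2001), 205--237.

\bibitem{We} B. Wennberg, Regularity in the Boltzmann equation and the Radon transform, Comm. Partial Differential Equations 19 (1994), 2057--2074.

\end{thebibliography}
\end{document}
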